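\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\Zq}{\mathbb{Z}_q}
\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\Kab}{\mathcal{K}_{a,b,n}}
\newcommand{\Gnp}{\mathcal{G}_{n,p}}
\newcommand{\Bnp}{\mathcal{B}_{n,n,p}}

\title{Worst-Case to Rare-Case Reductions\\ for Counting Bicliques and Arbitrary Subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

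\begin{abstract}
Hirahara and Shimizu (SODA 2021) proved that counting $K_{a,b}$ subgraphs in a random bipartite graph with success probability $1-1/\polylog(n)$ is as hard as counting them in the worst case. We lower the required success probability to $n^{-\Omega(1)}$, for the same problem and the same distribution, and we extend the result to every subgraph. Our reductions are uniform and unconditional. Below, $T\ge n^2$ is the running time of the average-case algorithm.
\begin{description}
\item[Exact Counting.] Counting $K_{a,b}$ subgraphs in a random bipartite graph with success probability $\eps$ yields a worst-case algorithm with running time $T(\log n/\eps)^{O(1)}$. The same holds for every fixed graph $H$ in an Erd\H{o}s--R\'enyi graph.
\item[Modular Counting.] For every fixed $k$, computing the parity of the number of $k$-cliques on a $\frac12+\eps$ fraction of graphs yields a worst-case algorithm with running time $T(\log n/\eps)^{O(1)}$. This answers a question of Boix-Adser\`a, Brennan, and Bresler and of Goldreich, which had been settled only for triangles.
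\item[Quadratic Overhead.] For the parity of the number of colorful copies of any connected graph, the running time improves to $\widetilde O(T/\eps^2)$.
\end{description}
The main idea is to resample the edges inside many disjoint blocks of one random graph. An alternating sum of the resulting counts equals a sum of counts of independent small instances, to which an XOR-type lemma applies.
\end{abstract}

\section{Introduction}

A worst-case-to-average-case reduction shows that a hard problem has many hard instances. How many depends on the error that the reduction tolerates. A reduction that tolerates little error leaves open the possibility that $99\%$ of the instances are easy. For applications such as Proof of Work, one wants a \emph{sharp threshold}: an algorithm that is polynomially faster than the best worst-case algorithm should fail on nearly all instances.

Hirahara and Shimizu~\cite{HS21} looked for such a threshold in the problem of counting copies of the biclique $K_{a,b}$. They worked with the last of the following distributions.

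\begin{definition}[Random Graphs]
Let $\Gnp$ and $\mathcal B_{n_1,n_2,p}$ be the distributions obtained from $K_n$ and $K_{n_1,n_2}$, respectively, by keeping each edge independently with probability $p$. Let $\Kab$ be the uniform mixture of $\mathcal B_{a'n,b'n,1/2}$ over $1\le a'\le a$ and $1\le b'\le b$.
\end{definition}

Their main theorem \cite[Theorem~1.2]{HS21} gives an $n^{a+o(1)}$-time algorithm for $a\ge8$, together with a lower bound under the Strong Exponential Time Hypothesis (SETH). For $a\ge3$, $\delta>0$, and a suitable $b$, it says that no $n^{a-\delta}$-time algorithm counts $K_{a,b}$ subgraphs on $\Kab$ with success probability $1-1/\polylog(n)$.

This lower bound has two shortcomings. First, it certifies only a vanishing fraction of the graphs as hard. To reach small success probabilities, \cite{HS21} changes the task and asks for the counts of many independent graphs at once. Second, recent preprints refute the Exponential Time Hypothesis, and with it SETH (see \cite{Ope26} and the account in~\cite{Fis26}). One therefore wants a threshold that does not depend on a conjectured value of the exponent.

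Our first result addresses both. Throughout, $p\in(0,1)$ is a fixed rational number, and $T\ge n^2$ and $\eps\in(0,1]$ may depend on $n$. A \emph{worst-case algorithm} is a randomized algorithm that is correct with probability at least $2/3$ on every input.

\begin{theorem}[Worst-Case to Rare-Case Reduction for Counting $K_{a,b}$]\label{thm:main}
For all constants $a,b\ge1$ there is a constant $C$ with the following property. Suppose that a time-$T$ algorithm counts the $K_{a,b}$ subgraphs of $G\sim\Kab$ with success probability $\eps$. Then a worst-case algorithm counts the $K_{a,b}$ subgraphs of $n$-vertex graphs in time $T(\log n/\eps)^{C}$. The same statement holds for $\Bnp$ in place of $\Kab$.
\end{theorem}

Let $\tau$ be the infimum of the exponents of worst-case algorithms for counting $K_{a,b}$. Theorem~\ref{thm:main} shows that, for $0<\delta\le\tau-2$, no $n^{\tau-\delta}$-time algorithm has success probability $n^{-\delta/(2C)}$ for all large $n$. This holds whatever the value of $\tau$ is. An inverse polynomial is the right order of magnitude, because a random guess succeeds with probability $\Omega(n^{-a-b})$.

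The proof in \cite{HS21} uses SETH only through the $a$-Orthogonal Vectors ($a$-OV) conjecture, which to our knowledge has not been refuted. Under this weaker assumption we obtain the following form of their lower bound.

\begin{corollary}[Average-Case Complexity of Counting $K_{a,b}$]\label{cor:ov}
Let $a\ge3$ and assume the $a$-OV conjecture. For every $\delta>0$ there are constants $b$ and $\gamma>0$ such that no $n^{a-\delta}$-time algorithm counts the $K_{a,b}$ subgraphs of a single graph $G\sim\Kab$ with success probability $n^{-\gamma}$ for all large $n$.
\end{corollary}

The reduction extends from bicliques to all graphs.

\begin{theorem}[Worst-Case to Rare-Case Reduction for Any Subgraph]\label{thm:all}
Fix any graph $H$. Suppose that a time-$T$ algorithm counts the $H$-subgraphs of $G\sim\Gnp$ with success probability $\eps$. Then a worst-case algorithm counts the $H$-subgraphs of $n$-vertex graphs in time $T(\log n/\eps)^{O(1)}$. The same holds for induced subgraphs and for homomorphisms.
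\end{theorem}

We next consider modular counting. Boix-Adser\`a, Brennan, and Bresler~\cite{BBB19} and Goldreich~\cite{Gol20} gave reductions for the parity of the number of $k$-cliques that tolerate an error exponentially small in $k^2$, and they asked whether more error can be tolerated. In particular, Goldreich asked for an $\widetilde O(n^2)$-time reduction tolerating any constant error below $1/2$. We give one. In the next two statements, the \emph{colorful $H$-count} of a graph with vertex classes $(V_u)_{u\in V(H)}$ is the number of ways to choose a vertex from each class so that every edge of $H$ is realized.

\begin{theorem}[Counting Modulo a Prime]\label{thm:mod}
Fix a connected graph $H$, and let $q$ be a prime. Suppose that a time-$T$ algorithm counts the $H$-subgraphs of $G\sim\Gnp$ modulo $q$ with success probability $\frac1q+\eps$. Then a worst-case algorithm computes the colorful $H$-count modulo $q$, for classes of size $n$, in time $T(q\log n/\eps)^{O(1)}$. If $H=K_k$, it also counts the $k$-cliques of $n$-vertex graphs modulo $q$.
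\end{theorem}

The exponents of $1/\eps$ above grow exponentially with $|E(H)|$, and we do not know whether they can be made absolute constants. For the colorful parity problem they can.

\begin{theorem}[Colorful Parity with Quadratic Overhead]\label{thm:col}
Fix a connected graph $H$. Consider random graphs in which each pair in $V_u\times V_v$, $uv\in E(H)$, is an edge independently with probability $1/2$. Suppose that, for every common class size up to $n$, a time-$T$ algorithm computes the parity of the colorful $H$-count with success probability $\frac12+\eps$. Then a worst-case algorithm computes this parity, for classes of size $n$, in time $T\eps^{-2}\polylog(n/\eps)$.
\end{theorem}

The exponent $2$ is the usual limit for black-box reductions: $o(\eps^{-2})$ answers, each flipped independently with probability $\frac12-\eps$, are statistically indistinguishable from coin tosses.

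\section{Overview of Our Proof Techniques}

\subsection{From One Random Graph to a Sum of Instances}
Let $H$ be connected with $d$ edges. Inside a random graph, reserve $m$ vertex-disjoint blow-ups of $H$, called blocks. For $e\in E(H)$, let $E_e$ consist of the pairs that correspond to $e$ in all the blocks. Draw the edges in each $E_e$ twice and the rest of the graph once. Choosing one of the two draws for every $e$ gives $2^d$ graphs, each with the original distribution.

Consider the alternating sum of their $H$-counts. A copy of $H$ cancels unless it meets every $E_e$, and by connectivity a surviving copy lies in a single block. The alternating sum is therefore a sum of $m$ \emph{independent} colorful counts, with edge weights in $\{-1,0,1\}$. Moreover, $d$ applications of the Cauchy--Schwarz inequality show that an algorithm with success probability $\eps$ is correct on all $2^d$ graphs with probability at least $\eps^{2^d}$. This bound does not depend on $m$.

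This use of Cauchy--Schwarz is the box-norm argument of Babai, Nisan, and Szegedy~\cite{BNS92}, which Viola and Wigderson~\cite{VW08} used to prove XOR lemmas for polynomials and protocols. Alternating sums of subgraph counts appear in the low-error reductions of \cite{Gol20,DLW20}. The new step is to take differences in block-diagonal directions, so that a solver for one instance becomes a solver for a long sum.

\subsection{Decoding the Sum}
It remains to compute one colorful count from a weak predictor for the sum. We assemble this part from known ideas, and we prove the version we need in full. A random instance is placed at a random position among instances whose answers are known, as in the sampler view of direct products~\cite{IJKW10,HS23}. A worst-case instance is written as a sum of random ones, a variant of the expansion in~\cite{BBB19}. The known answers are then produced size by size through downward self-reducibility. This last technique is due to Impagliazzo and Wigderson~\cite{IW01} (see also \cite{TV07}). The term \emph{sample-aided} comes from the fine-grained work of Goldreich and Rothblum~\cite{GR20}.

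\subsection{Avoiding the Repeated Squaring}
For Theorem~\ref{thm:col} we cannot afford to lose $\eps^{2^d}$. The colorful count is linear in each of its $d$ matrices. We fix $d-1$ of them and decode the remaining linear function in the manner of Goldreich and Levin~\cite{GL89}. This works only for rare choices of the fixed matrices, but we can recognize those choices, and each gives linear equations involving the desired answer. The box inequality now enters only the analysis, where it shows that the equations determine the answer. The decoder needs the answers to auxiliary instances, but these involve one input matrix fewer. After $d$ rounds they no longer involve the input.

\subsection{Related Work}
\paragraph*{Reductions with Small Error.}
Worst-case-to-average-case reductions for subgraph counts on binomial random graphs were given in \cite{BBB19,Gol20,DLW20,HS21}. For $p=1/2$, the best general error bound we know follows from Amireddy, Behera, Paraashar, Srinivasan, and Sudan~\cite{ABPSS24}. They locally correct degree-$d$ polynomials on the Boolean cube from any constant error below $2^{-d-1}$, and list-correct them below $2^{-d}$. At error $2^{-d}$ the list size becomes unbounded, so our results have to use more than the degree of the counting polynomial.

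\paragraph*{Reductions with Large Error.}
Goldreich and Rothblum~\cite{GR18} handled small success probabilities for counting cliques on a specially constructed distribution. The results of \cite{HS21} in this regime concern tuples or disjoint unions of random graphs. For a single binomial random graph, the earlier results we know concern triangles. They are due to Hirahara and Shimizu~\cite{HS22,HS23} and to Couteau, Melissaris, and Sajith~\cite{CMS26}. The latter give a uniform reduction for triangle parity with overhead $O(\eps^{-2})$, which in that case is better than Theorem~\ref{thm:mod}. Nareddy and Mishra~\cite{NM24} treat the parity of $k$-cliques for every $k$ when the set of wrongly answered graphs is chosen at random. In our results that set is arbitrary.

\paragraph*{Amplification for Sums.}
XOR lemmas for sums of real-valued and of $\Zq$-valued functions were proved by Li and Vasudevan~\cite{LV25} and by Shimizu and Yasunaga~\cite{SY26}. Lemma~\ref{lem:avg} is an elementary statement of this kind, with weak parameters.

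\subsection{Organization}
Section~\ref{sec:def} fixes notation. Section~\ref{sec:box} turns one random graph into a sum of instances, and Section~\ref{sec:sum} decodes the sum. Section~\ref{sec:app} combines the two to prove Theorems~\ref{thm:main}, \ref{thm:all}, and~\ref{thm:mod} and Corollary~\ref{cor:ov}. Section~\ref{sec:col} proves Theorem~\ref{thm:col}.

\section{Formal Definitions}\label{sec:def}

\paragraph*{Notation and Computational Model.}
We use the word RAM with $O(\log n)$-bit words. Logarithms are binary, and $n$ exceeds a large constant. Hidden constants may depend on $p$ and on the fixed graphs. A success probability is a lower bound, taken over both the input and the coins of the algorithm. Every call to an algorithm uses fresh coins. Our reductions are given $n$ and $\eps$, and they use the average-case algorithm only as an oracle. We bound their expected running times, which suffices by truncation and repetition.

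\paragraph*{Subgraph Counts.}
A \emph{pattern} is a graph with at least one edge and no isolated vertex. We write $\sub(F,G)$ for the number of subgraphs of $G$ isomorphic to $F$, and $\hom(F,G)$ for the number of homomorphisms from $F$ to $G$.

Let $F$ be a pattern with $k$ vertices and $d$ edges, oriented arbitrarily. An \emph{instance of size $w$} is a tuple $x=(x_e)_{e\in E(F)}$ of $w\times w$ matrices over $\mathbb Z$ or $\Zq$. Define
\[
P_F(x)=\sum_{\sigma\colon V(F)\to[w]}\ \prod_{e=(u,v)\in E(F)}x_e[\sigma(u),\sigma(v)].
\]
On $0/1$ matrices this is the colorful $F$-count. If every $x_e$ is the adjacency matrix of $G$, it equals $\hom(F,G)$. Padding the matrices with zeros does not change it.

\begin{fact}\label{fact:P}
The polynomial $P_F$ has the following properties.
\begin{enumerate}
\item It is linear in each matrix $x_e$, and it is the product of the polynomials of the components of $F$.
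\item Let $x$ have size $rw$, and cut its matrices into $w\times w$ blocks. For $\pi\colon V(F)\to[r]$, let $x^\pi_{(u,v)}$ be block $(\pi(u),\pi(v))$ of $x_{(u,v)}$. Then $P_F(x)=\sum_\pi P_F(x^\pi)$.
\item If $F$ is connected and $x$ is block diagonal, with diagonal blocks forming instances $y_1,\dots,y_r$, then $P_F(x)=\sum_iP_F(y_i)$.
\end{enumerate}
\end{fact}
\begin{proof}
Item 1 is immediate. For item 2, group the maps $\sigma$ by the blocks containing their values. In item 3, a nonconstant $\pi$ separates the endpoints of some edge, so it contributes zero.
\end{proof}

\paragraph*{Distributions.}
Let $\mathcal G$ be a distribution on graphs with $O(n)$ vertices that can be sampled in time $O(n^2)$. A $k$-vertex pattern $F$ \emph{fits} in $\mathcal G$ if there are known disjoint vertex sets $V_u$, $u\in V(F)$, of size $\lfloor n/k\rfloor$ with the following property: the pairs in $V_u\times V_v$, $uv\in E(F)$, are edges with probability $p$, independently of each other and of the rest of the graph. Every pattern fits in $\Gnp$. Every bipartite pattern fits in $\Bnp$, and also in $\Kab$ with $p=1/2$, using the first $n$ vertices of each side.

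Let $\nu$ be the law of the difference of two independent Bernoulli$(p)$ variables. Let $\mathcal D_w$ be the distribution on instances of size $w$ whose entries are independent with law $\nu$.

\begin{definition}[Sum Predictor]
A \emph{$(w,m,\eta)$-sum predictor for $F$ modulo $q$} is a randomized algorithm $B$ with outputs in $\Zq$ such that, for some nontrivial character $\chi$ of $\Zq$ and independent $y_1,\dots,y_m\sim\mathcal D_w$,
\[
\Bigl|\E\,\chi\Bigl(B(y_1,\dots,y_m)-\sum_{i=1}^mP_F(y_i)\Bigr)\Bigr|\ge\eta .
\]
\end{definition}

Our algorithms never need to know $\chi$. For a random variable $Z\in\Zq$ we have $\Pr[Z=0]=\frac1q\sum_\chi\E\chi(Z)$, and hence
\begin{equation}\label{eq:char}
\Pr[Z=0]\ge\tfrac1q+\eta\quad\Longrightarrow\quad|\E\chi(Z)|\ge\eta\ \text{ for some nontrivial }\chi.
\end{equation}

\begin{definition}[Sample-Aided Algorithm]
A \emph{sample-aided algorithm} for $P_F\bmod q$ at size $w$ has two phases. The first phase sees no input. It produces a state and $Q$ instances of size $w$, called \emph{examples}. The second phase receives the state, the values of $P_F\bmod q$ on the examples, and an input $x$ of size $w$. It outputs a guess for $P_F(x)\bmod q$. The algorithm is \emph{worst-case} if, for each fixed $x$, the guess is correct with probability at least $2/3$ over the coins of both phases.
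\end{definition}

\section{From One Random Graph to a Sum of Instances}\label{sec:box}

This section proves the two lemmas from which we build sum predictors. The first is standard. Let $\mathcal C$ denote complex conjugation, and let $|\omega|$ denote the Hamming weight of $\omega\in\{0,1\}^d$.

\begin{lemma}[Box Inequality; cf.\ \cite{BNS92,VW08}]\label{lem:box}
Let $R,X_1,\dots,X_d$ be independent finite random variables, where $d\ge1$. Let $X_e^0,X_e^1$ be independent copies of $X_e$. For every complex-valued function $\Phi$,
\[
\E\prod_{\omega\in\{0,1\}^d}\mathcal C^{\,d-|\omega|}\,\Phi(R,X_1^{\omega_1},\dots,X_d^{\omega_d})\ \ge\ \bigl|\E\Phi(R,X_1,\dots,X_d)\bigr|^{2^d}.
\]
\end{lemma}
\begin{proof}
Put $\Phi_0=\Phi$. Let $\Phi_j$ be $\Phi_{j-1}$ evaluated at $X_j^1$, times the conjugate of $\Phi_{j-1}$ evaluated at $X_j^0$, with all other arguments shared. Then
$\E\Phi_j=\E\bigl|\E_{X_j}\Phi_{j-1}\bigr|^2\ge|\E\Phi_{j-1}|^2$.
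The left-hand side of the lemma is $\E\Phi_d$.
\end{proof}

\paragraph*{The Construction.}
Let $F$ be a pattern with $k$ vertices and $d$ edges that fits in $\mathcal G$, and suppose that $kmw\le n$. Shrink each $V_u$ to size $mw$ and identify it with $[m]\times[w]$. For each edge $e=(u,v)$ of $F$, choose a set $E_e\subseteq V_u\times V_v$. We will use two choices:
\begin{itemize}
\item the \emph{full} set, consisting of the pairs $((i,s),(i,s'))$ with $i\in[m]$ and $s,s'\in[w]$;
\item the \emph{thin} set, consisting of the pairs $((i,1),(i,1))$ with $i\in[m]$.
\end{itemize}
Describe $G\sim\mathcal G$ by the independent variables $X_e$, the edge indicators on $E_e$, and $R$, the rest of the graph including its vertex set. Take independent copies $X_e^0,X_e^1$. For $\omega\in\{0,1\}^{E(F)}$, let $G^\omega$ be the graph described by $R$ and $(X_e^{\omega_e})_e$. Let $Y_e=X_e^1-X_e^0$, extended by zeros to a matrix on $V_u\times V_v$. For a function $\phi$ on graphs, put
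\[
\Delta\phi=\sum_{\omega}(-1)^{d-|\omega|}\phi(G^\omega).
\]
For a randomized algorithm $A$, define $\Delta A$ in the same way from $2^d$ independent calls.

\begin{lemma}[Cancellation]\label{lem:cancel}
We have $\Delta\sub(F,\cdot)=P_F(Y)$. Moreover, let $F'$ be a pattern that has fewer than $d$ edges, or has $d$ edges and at most $k$ vertices. Then
\[
\Delta\hom(F',\cdot)=
\begin{cases}|\Aut(F)|\cdot P_F(Y)&\text{if }F'\cong F,\\ 0&\text{otherwise.}\end{cases}
\]
\end{lemma}
\begin{proof}
Write $G[g]$ for the indicator that the pair $g$ is an edge. Then $\hom(F',G)$ is a sum over the maps $\psi\colon V(F')\to V(G)$ that collapse no edge. The term of $\psi$ is $\prod_{g\in M}G[g]$, where $M$ is the set of images of the edges of $F'$. Note that $|M|\le d$.

If $M$ misses some $E_e$, the term does not depend on $\omega_e$, and $\Delta$ sends it to zero. Suppose that $M$ meets all of the $d$ disjoint sets $E_e$. Then $M$ consists of exactly one pair $g_e$ from each, and $\Delta$ sends the term to $\prod_eY_e[g_e]$. In this case $F'$ has $d$ edges, so it has at most $k$ vertices. Since $F$ has no isolated vertex, $M$ touches all $k$ sets $V_u$. Thus $\psi$ is injective, and its image has exactly one vertex in each $V_u$. It follows that $M$ is the copy of $F$ on these vertices, and that $\psi$ is an isomorphism from $F'$ onto it.

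Hence nothing survives unless $F'\cong F$. If $F'\cong F$, the surviving sets $M$ correspond to those terms of $P_F(Y)$ whose pairs all lie in the sets $E_e$, and the other terms of $P_F(Y)$ vanish. Each such $M$ arises from $|\Aut(F)|$ maps. The same argument applies to $\sub(F,\cdot)$, where each $M$ arises once.
\end{proof}

\paragraph*{Prescribing the Differences.}
If $E_e$ is full, then $Y_e$ is block diagonal, and the entries of its $m$ blocks are independent with law $\nu$. We may take these blocks as input and sample $(X^0_e,X_e^1)$ conditionally on them. An entry $1$ forces the pair of bits $(0,1)$, and an entry $-1$ forces $(1,0)$. For an entry $0$, we choose $(1,1)$ with probability $p^2/(p^2+(1-p)^2)$, and $(0,0)$ otherwise. When the input entries are independent with law $\nu$, the graphs $G^\omega$ have exactly the joint distribution defined above. Constructing them takes time $O(n^2)$.

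\section{A Uniform Fine-Grained Sum Lemma}\label{sec:sum}

In this section we turn sum predictors into a worst-case algorithm. Fix a pattern $F$ with $k$ vertices and $d$ edges, and write $P$ for $P_F\bmod q$.

\begin{theorem}[Sum Lemma]\label{thm:sum}
Fix a constant $K\ge1$. There is a constant $c$ with the following property. Let $q$ be a prime, let $\eta\in(0,1]$, and let $m\ge(q\log n/\eta)^c$. Suppose that a time-$O(T)$ algorithm is a $(w,m,\eta)$-sum predictor for $F$ modulo $q$ for every $w$ with $Kmw\le n$. Then a worst-case algorithm computes $P$ on instances of size $O(n)$ in time $Tm^{O(1)}$.
\end{theorem}

The proof has three steps. In the first two, we fix $w$ with $Kmw\le n$ and call the predictor $B$.

\subsection{Step 1: Solving Random Instances with Examples}

\begin{lemma}\label{lem:avg}
There is a sample-aided algorithm with $m^2$ examples and running time $Tm^{O(1)}$ that errs on an independent input $y\sim\mathcal D_w$ with probability at most $12q^4/(m\eta^2)$.
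\end{lemma}
\begin{proof}
We view distributions on $\Zq$ as vectors in $\mathbb R^q$ with the Euclidean norm. Let $S_z$ be the isometry that shifts a distribution by $z\in\Zq$. Let $\mu$ be the law of
$Z=B(y_1,\dots,y_m)-\sum_iP(y_i)$, and put $\sigma=\eta/q^2$.

We first show that the shifts of $\mu$ are far apart. For $z\ne0$, primality of $q$ gives $|\chi(z)-1|\ge2\sin(\pi/q)\ge4/q$. Also $\sum_v\chi(v)(S_z\mu-\mu)(v)=(\chi(z)-1)\E\chi(Z)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:far}
\|S_z\mu-\mu\|\ge4\eta/q^{3/2}\ge4\sigma\qquad(z\ne0).
\end{equation}

Next we show that fixing one input barely changes $\mu$. Let $\mathbf 1_Z\in\mathbb R^q$ be the indicator vector of $Z$, and let $D_i=\E[\mathbf 1_Z\mid y_i]-\mu$. The $D_i$ are independent with mean zero. Therefore $V=\sum_i\E\|D_i\|^2$ satisfies
\[
V=\E\Bigl\langle\mathbf 1_Z,\sum_iD_i\Bigr\rangle\le\Bigl(\E\Bigl\|\sum_iD_i\Bigr\|^2\Bigr)^{1/2}=\sqrt V,
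\]
so $V\le1$. Define $\mu_y=\frac1m\sum_i\E[\mathbf 1_Z\mid y_i=y]$. By convexity, $\E_y\|\mu_y-\mu\|^2\le1/m$.

Now we describe the algorithm. Its examples are independent instances $y_{j,i}\sim\mathcal D_w$ for $j,i\in[m]$. On input $y$, it chooses uniform $i_1,\dots,i_m\in[m]$ and computes, for each $j\in[m]$,
\begin{align*}
Z_j&=B(y_{j,1},\dots,y_{j,m})-\sum_iP(y_{j,i}),\\
Z'_j&=B(y_{j,1},\dots,y_{j,i_j-1},y,y_{j,i_j+1},\dots,y_{j,m})-\sum_{i\ne i_j}P(y_{j,i}).
\end{align*}
Let $\hat\mu$ and $\hat\mu'$ be the empirical distributions of $(Z_j)_j$ and $(Z'_j)_j$. The algorithm outputs a $z$ that minimizes $\|\hat\mu'-S_z\hat\mu\|$.

The $Z_j$ are independent with law $\mu$. Given $y$, the $Z_j'$ are independent with law $S_{P(y)}\mu_y$. Thus each of
\[
\|\hat\mu-\mu\|,\qquad\|\hat\mu'-S_{P(y)}\mu_y\|,\qquad\|\mu_y-\mu\|
\]
has second moment at most $1/m$. By Markov's inequality, all three are below $\sigma/2$ except with probability $12/(m\sigma^2)$. In that case $\|\hat\mu'-S_z\hat\mu\|$ is below $3\sigma/2$ for $z=P(y)$. By~\eqref{eq:far}, it is above $5\sigma/2$ for every other $z$.
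\end{proof}

\subsection{Step 2: From Random Instances to All Instances}

\begin{lemma}\label{lem:worst}
If $c$ is large enough, there is a worst-case sample-aided algorithm at size $w$ with $m^2$ examples and running time $Tm^{O(1)}$.
\end{lemma}
\begin{proof}
Let $\rho=p(1-p)\le1/4$. The nontrivial Fourier coefficients of $\nu$ modulo $q$ are
\[
1-4\rho\sin^2(\pi j/q)\in[0,\,1-16\rho/q^2],\qquad 0<j<q.
\]
Let $\Sigma_t$ be a sum of $t$ independent samples from $\nu$. Fourier inversion gives
$\bigl|q\Pr[\Sigma_t\equiv z]-1\bigr|\le q\exp(-16\rho t/q^2)$ for every $z\in\Zq$.
Choose $t=O(q^2\log(qn))$ so that this bound is at most $\zeta=1/(3dn^2)$ for both $t-1$ and $t$.

Let $x$ be an instance over $\Zq$. Independently for each entry $z$ of each $x_e$, draw $t$ samples from $\nu$ conditioned on their sum being $z$ modulo $q$. Rejection sampling takes $O(q)$ expected trials per entry. We obtain matrices with $x_e\equiv y_e^{(1)}+\dots+y_e^{(t)}$. By linearity,
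\begin{equation}\label{eq:expand}
P(x)=\sum_{l\in[t]^{E(F)}}P(y^l),\qquad\text{where }y^l=(y_e^{(l_e)})_e .
\end{equation}

Fix $l$. The at most $dn^2$ entries of $y^l$ are independent. An entry with target $z$ takes the value $\xi$ with probability
\[
\nu(\xi)\,\frac{\Pr[\Sigma_{t-1}\equiv z-\xi]}{\Pr[\Sigma_t\equiv z]}\le\nu(\xi)\,\frac{1+\zeta}{1-\zeta}\le\nu(\xi)(1+3\zeta).
\]
So the law of $y^l$ is pointwise at most $(1+3\zeta)^{dn^2}<3$ times $\mathcal D_w$.

Evaluate every term of~\eqref{eq:expand} by Lemma~\ref{lem:avg}, using one set of examples. Each $y^l$ is independent of the examples, so the total error probability is at most $36t^dq^4/(m\eta^2)$. For large $c$ this is at most $1/3$. Then also $t^d\le m$, which gives the time bound.
\end{proof}

\subsection{Step 3: Removing the Examples}

\begin{lemma}[cf.\ \cite{IW01,TV07,GR20}]\label{lem:boot}
Suppose that one sample-aided algorithm is worst-case at each size $w=1,2,4,\dots,2^J\le n$, with at most $Q$ examples and running time at most $W\ge4^J$. Then an ordinary worst-case algorithm computes $P$ at size $2^J$ in time $QW\polylog(nQ)$.
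\end{lemma}
\begin{proof}
At each size, run the first phase $r=\Theta(\log(nQ))$ times independently. Once the examples of a size are labeled with values, we can take a \emph{vote} on any instance of that size: run the second phase for all $r$ copies and return the majority answer.

Label the examples of size $1$ directly. For $j=1,\dots,J$, label each example of size $2^j$ by splitting it into $2^k$ instances of size $2^{j-1}$ (Fact~\ref{fact:P}) and voting on each of them. Finally, vote on the input. There are at most $2^kJrQ+1$ votes. A vote uses only stored labels, so it costs $O(rW)$.

For correctness, consider the same execution with every vote supplied with the true labels. The instance being voted on is independent of the $r$ first phases used in that vote. Each vote is therefore wrong with probability $e^{-\Omega(r)}$, and with probability at least $2/3$ no vote is wrong. On this event, induction on $j$ shows that the actual execution has the true labels and the same outcome.
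\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
If $Km>n$, exhaustive evaluation takes time $m^{O(1)}$. Otherwise, let $2^J$ be the largest power of two that is at most $n/(Km)$. Lemmas~\ref{lem:worst} and~\ref{lem:boot} compute $P$ at size $2^J$ in time $Tm^{O(1)}$. By Fact~\ref{fact:P}, an instance of size $O(n)$ splits into $O(m^k)$ instances of size $2^J$. Solve each of them $O(\log m)$ times, take majorities, and add the results.
\end{proof}

\section{Average-Case Complexity of Subgraph Counting}\label{sec:app}

\subsection{Application 1: Counting Modulo a Prime}

\begin{proof}[Proof of Theorem~\ref{thm:mod}]
We may assume that $H$ has $k\ge2$ vertices and $d\ge1$ edges. Let $A$ be the given algorithm. By~\eqref{eq:char}, there is a nontrivial $\chi$ for which
\[
\Phi(G)=\E_A\chi\bigl(A(G)-\sub(H,G)\bigr)
\]
satisfies $|\E_G\Phi(G)|\ge\eps$.

Let $kmw\le n$. Given $y_1,\dots,y_m\sim\mathcal D_w$, run the construction of Section~\ref{sec:box} for $F=H$, with every $E_e$ full and with $y_1,\dots,y_m$ as the diagonal blocks of $Y$. Output $\Delta A$. By Lemma~\ref{lem:cancel} and Fact~\ref{fact:P}, we have $\Delta\sub(H,\cdot)=\sum_iP_H(y_i)$. The calls to $A$ use independent coins, so Lemma~\ref{lem:box} gives
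\[
\E\chi\Bigl(\Delta A-\sum_iP_H(y_i)\Bigr)=\E\prod_\omega\mathcal C^{\,d-|\omega|}\Phi(G^\omega)\ge\eps^{2^d}.
\]
We thus have a $(w,m,\eta)$-sum predictor with $\eta=\eps^{2^d}$. Apply Theorem~\ref{thm:sum} with $K=k$ and $m=\lceil(q\log n/\eta)^c\rceil$.

For the last assertion, orient the edges of $K_k$ from smaller to larger vertices. Let every $x_e$ be the strict upper triangle of the adjacency matrix of $G$. Only increasing maps $\sigma$ then contribute to $P_{K_k}(x)$, so $P_{K_k}(x)=\sub(K_k,G)$.
\end{proof}

\subsection{Application 2: Exact Counting}

For a general graph $H$, counting $H$-subgraphs may be harder than evaluating $P_H$. Following Curticapean, Dell, and Marx~\cite{CDM17}, we therefore work with linear combinations of homomorphism counts. We recover the terms one at a time.

\begin{theorem}\label{thm:motif}
Let $\mathcal F$ be a set of pairwise nonisomorphic patterns of constant size, all of which fit in $\mathcal G$. Let $\phi=\sum_{F\in\mathcal F}c_F\hom(F,\cdot)$, where the $c_F$ are given nonzero integers of $O(\log n)$ bits. Suppose that a time-$T$ algorithm $A$ computes $\phi$ on $\mathcal G$ with success probability $\eps$. Then, for every $F\in\mathcal F$, a worst-case algorithm computes $\hom(F,\cdot)$ on $O(n)$-vertex graphs in time $T(\log n/\eps)^{O(1)}$.
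\end{theorem}
\begin{proof}
We use induction on $|\mathcal F|$; the empty case is trivial. We may assume that $A$ outputs integers of $O(\log n)$ bits. Choose $F\in\mathcal F$ with the largest number $d$ of edges and, subject to this, the largest number $k$ of vertices. Let $F_1,\dots,F_h$ be its components, and put $\lambda=\eps^{2^d}$.

\emph{A predictor for $F_1$.}
Let $kmw\le n$, and let $y_1,\dots,y_m\sim\mathcal D_w$ be instances for $F_1$. Run the construction of Section~\ref{sec:box} for $F$. On the edges of $F_1$, use full sets and prescribe the blocks $y_1,\dots,y_m$. On the other edges, use thin sets and fresh randomness. Lemma~\ref{lem:cancel} and Fact~\ref{fact:P} give
\[
\Delta\phi=U\cdot\sum_{i=1}^mP_{F_1}(y_i),\qquad U=c_F\,|\Aut(F)|\prod_{j=2}^hU_j,
\]
where
\[
U_j=\sum_{i=1}^m\ \prod_{e\in E(F_j)}Y_e[(i,1),(i,1)].
\]
We can compute $U$ directly. The predictor outputs $\Delta A/U$ if $U\ne0$ and the quotient is an integer. Otherwise it outputs $0$.

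Apply Lemma~\ref{lem:box} to $\Phi(G)=\Pr_A[A(G)=\phi(G)]$. It shows that all $2^d$ calls to $A$ are correct with probability at least $\lambda$.

Each $U_j$ is a sum of $m$ independent symmetric variables in $\{-1,0,1\}$, each nonzero with a fixed positive probability. Except with probability $e^{-\Omega(m)}$, there are $\Omega(m)$ nonzero terms. Given which terms are nonzero, their signs are independent and uniform. Hence $\Pr[U=0]=O(m^{-1/2})$. This is at most $\lambda/2$ once $m\ge c'\lambda^{-2}$, for a suitable constant $c'$. For such $m$, the predictor outputs the integer $\sum_iP_{F_1}(y_i)$ with probability at least $\lambda/2$.

\emph{Computing $\hom(F,\cdot)$.}
Let $q\ge4/\lambda$ be a prime, so that $\lambda/2\ge1/q+\lambda/4$. By~\eqref{eq:char}, reducing the output modulo $q$ gives a $(w,m,\lambda/4)$-sum predictor for $F_1$. Take $m=(q\log n/\lambda)^{O(1)}$ large enough for both the bound above and Theorem~\ref{thm:sum} with $K=k$. That theorem then computes $\hom(F_1,\cdot)\bmod q$ in time $Tm^{O(1)}$.

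The value $\hom(F_1,G)$ is $O(n^k)$, so it is determined by its residues modulo the first $O(\log n)$ primes above $4/\lambda$. These primes are at most $(\log n/\lambda)^{O(1)}$. Error reduction and Chinese remaindering therefore compute $\hom(F_1,\cdot)$ in time $T(\log n/\eps)^{O(1)}$. Any component can play the role of $F_1$, and $\hom(F,\cdot)=\prod_j\hom(F_j,\cdot)$. We obtain a worst-case algorithm $A_F$ for $\hom(F,\cdot)$ within the claimed time.

\emph{The remaining terms.}
The algorithm $A-c_FA_F$ computes $\phi-c_F\hom(F,\cdot)$ on $\mathcal G$ with success probability $2\eps/3$, in time $T(\log n/\eps)^{O(1)}$. Apply the induction hypothesis to it. The induction has constant depth, so the total overhead remains $(\log n/\eps)^{O(1)}$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:all} and Corollary~\ref{cor:ov}}

We use the identity of Lov\'asz~\cite{Lov12} (see also \cite{CDM17}):
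\begin{equation}\label{eq:lovasz}
|\Aut(H)|\cdot\sub(H,G)=\sum_{\pi}(-1)^{|V(H)|-|\pi|}\prod_{I\in\pi}(|I|-1)!\ \cdot\hom(H/\pi,G).
\end{equation}
Here $\pi$ ranges over the partitions of $V(H)$ into independent sets, and $H/\pi$ is the simple graph obtained by contracting each part.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An independent set of $K_{a,b}$ lies within one side, so every $K_{a,b}/\pi$ is a biclique. All these patterns fit in $\Kab$ and in $\Bnp$. Collect isomorphic terms in~\eqref{eq:lovasz} and drop any with coefficient zero. Theorem~\ref{thm:motif} computes each remaining term on all $n$-vertex graphs, bipartite or not. After error reduction, \eqref{eq:lovasz} gives the count.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
By inclusion--exclusion over the non-edges of $H$, the number of induced embeddings of $H$ is a signed sum of the numbers of embeddings of its supergraphs on $V(H)$. Together with~\eqref{eq:lovasz}, this expresses each of the three counts, up to a fixed nonzero factor, as an integer combination of homomorphism counts.

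On $n$-vertex graphs, an isolated vertex multiplies a homomorphism count by $n$. Absorb these factors into the coefficients, collect isomorphic terms, drop zero terms, and subtract the constant term. Theorem~\ref{thm:motif} with $\mathcal G=\Gnp$ computes all the terms that remain.
\end{proof}

In $a$-OV, the input consists of $a$ sets of $n$ vectors in $\{0,1\}^{K\log n}$. The question is whether one can pick a vector from each set so that their coordinatewise product is zero. The $a$-OV conjecture says that for every $\delta>0$ there is a $K$ for which no randomized $O(n^{a-\delta})$-time algorithm decides this. The reduction in \cite[Sections~5.1 and~5.2]{HS21} shows the following: under this conjecture, for every $\delta>0$ there is a $b=b(a,\delta)$ such that no worst-case algorithm counts $K_{a,b}$ subgraphs in time $O(n^{a-\delta})$.

\begin{proof}[Proof of Corollary~\ref{cor:ov}]
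We may assume $\delta\le1$. Take $b=b(a,\delta/2)$ and $\gamma=\delta/(4C)$, with $C$ from Theorem~\ref{thm:main}. An algorithm as in the statement would give a worst-case algorithm with running time $n^{a-3\delta/4}\polylog(n)=O(n^{a-\delta/2})$. This contradicts the choice of $b$.
\end{proof}

\section{Colorful Parity with Quadratic Overhead}\label{sec:col}

In this section we prove Theorem~\ref{thm:col}. All matrices are over $\Ftwo$, and $P$ denotes $P_H\bmod2$. Number the edges of $H$ as $1,\dots,d$. We assume $d\ge2$, since otherwise $P$ can be evaluated in time $O(n^2)$. Let $A$ be the given algorithm. Put $\Lambda=\lceil\log(n/\eps)\rceil$ and $m=C_0\Lambda$, where $C_0$ is a large integer constant depending on $H$.

The main step removes one input matrix from the instances whose values we need.

\begin{lemma}[Eliminating One Matrix]\label{lem:elim}
Let $mw\le n$ and $j\in[d]$. There is a two-phase randomized algorithm with running time $T\eps^{-2}\Lambda^{O(1)}$ that behaves as follows. The first phase sees no input and generates a list $\mathcal S$ of $\Lambda^{O(1)}$ matrices of size $w$. The second phase receives an instance $x$ of size $w$, together with the values $P(z)$ for all $z$ such that
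\[
z_j\in\mathcal S\qquad\text{and}\qquad z_e\in\mathcal S\cup\{x_e\}\ \text{ for }e\ne j.
\]
For each fixed $x$, it outputs $P(x)$ with probability at least $1-2^{-\Lambda}$ over both phases.
\end{lemma}
\begin{proof}
By renumbering, assume $j=1$. The first phase draws independent uniform $mw\times mw$ matrices $R_{e,i}$ for $e\in[d]$ and $0\le i\le m$. The list $\mathcal S$ consists of their $w\times w$ blocks. For $r\in\Ftwo^m$, put
\[
R_e(r)=R_{e,0}+\sum_{i=1}^mr_iR_{e,i}.
\]
As $r$ varies, these matrices are uniform and pairwise independent.

For $i\in[m]$, let $x_e^{(i)}$ be the $mw\times mw$ matrix with $x_e$ in the $i$-th diagonal block and zeros elsewhere. Put $x_e^{(0)}=0$. For $v=(r,s_2,\dots,s_d)\in(\Ftwo^m)^d$, define
\[
Z(v)=\Bigl(R_e(r)+\sum_{i=1}^ms_{e,i}\,x_e^{(i)}\Bigr)_{e=2}^d,\qquad g_i(v)=P\bigl(x_1^{(i)},Z(v)\bigr).
\]
By Fact~\ref{fact:P}, every value $P(R_1(r'),Z(v))$ is a sum of $\Lambda^{O(1)}$ of the given values.

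\paragraph*{The form of $g_i$.}
Let $\mathcal H$ be the span of the multilinear monomials in $v$ that have degree at most $d-1$ and omit at least one of the groups $s_2,\dots,s_d$ entirely. Its dimension is $D=\Lambda^{O(1)}$. Since $H$ is connected, $P(x_1^{(i_1)},\dots,x_d^{(i_d)})$ equals $P(x)$ if the indices $i_1,\dots,i_d\in[m]$ coincide, and it is zero otherwise. Expanding by linearity gives
\begin{equation}\label{eq:form}
g_i(v)=P(x)\prod_{e=2}^ds_{e,i}+h_i(v)\quad\text{for some }h_i\in\mathcal H\qquad(i\in[m]).
\end{equation}

We claim that for any $h'_1,\dots,h'_m\in\mathcal H$,
\begin{equation}\label{eq:rare}
\Pr_v\Bigl[\ \prod_{e=2}^ds_{e,i}=h'_i(v)\text{ for all }i\in[m]\Bigr]\le(1-2^{1-d})^{m/2^d}.
\end{equation}
Introduce a uniform $s_1\in\Ftwo^m$. The probability equals $\E(-1)^{f}$, where
$f=\sum_i\prod_{e=1}^ds_{e,i}+\sum_is_{1,i}h'_i(v)$.
Apply Lemma~\ref{lem:box} with $R=r$ and $X_e=s_e$. Each monomial of the second sum omits some group $s_e$, so it cancels. The left-hand side of Lemma~\ref{lem:box} is therefore
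\[
\E(-1)^{\sum_i\prod_e(s^0_{e,i}+s^1_{e,i})}=(1-2^{1-d})^m,
\]
which proves~\eqref{eq:rare}.

\paragraph*{Evaluating $g_i$ at good points.}
For a tuple $Z$ of $d-1$ matrices of size $mw$, let $\beta(Z)=\E(-1)^{A(X,Z)+P(X,Z)}$, where $X$ is uniform. Let $\Theta$ be the set of powers of two in $[\eps/2,1]$. Note that $|\Theta|\le\Lambda$.

A \emph{test of $v$ at level $\theta\in\Theta$} does the following. For each $0\le i\le m$, it computes the average $a_i$ of
\[
(-1)^{A(x_1^{(i)}+R_1(r'),\,Z(v))\,+\,P(R_1(r'),\,Z(v))}
\]
over $128m/\theta^2$ independent uniform choices of $r'$. It \emph{accepts} $v$ if $a_0\ge\theta/2$.

The matrices $R_1(r')$ are independent of $Z(v)$. Given $Z(v)$, linearity shows that the displayed sign has mean $(-1)^{g_i(v)}\beta(Z(v))$. Apply Chebyshev's inequality to the average over all $r'$ and all coins of $A$, and then Hoeffding's inequality to the sample, each with deviation $\theta/8$. Except with probability $O(2^{-m}\theta^{-2})$, we get
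\begin{equation}\label{eq:acc}
\bigl|a_i-(-1)^{g_i(v)}\beta(Z(v))\bigr|<\theta/4 .
\end{equation}
Suppose that \eqref{eq:acc} holds for all $i$, and recall that $g_0=0$. If $\beta(Z(v))\ge\theta$, the test accepts. Whenever it accepts, we have $\beta(Z(v))>\theta/4$, so the signs of $a_1,\dots,a_m$ give the true values $g_1(v),\dots,g_m(v)$.

\paragraph*{The second phase.}
Put $\alpha_\theta=\eps/(2\Lambda\theta)$. At each level $\theta$, test $\lceil4m(D+1)/\alpha_\theta\rceil$ independent uniform points $v$. For each accepted point, write down the $m$ equations~\eqref{eq:form}. They are linear in the unknown $P(x)$ and the $mD$ unknown coefficients of $h_1,\dots,h_m$. Find a solution by Gaussian elimination and output its value for $P(x)$. If there is no solution, output $0$.

\paragraph*{Running time.}
Level $\theta$ makes $\Lambda^{O(1)}\cdot(\theta/\eps)\cdot\theta^{-2}\le\Lambda^{O(1)}\eps^{-2}$ calls to $A$. Each call needs $n^2\Lambda^{O(1)}$ additional work. The linear system has $\Lambda^{O(1)}/\eps$ equations in $\Lambda^{O(1)}$ unknowns. This gives the claimed bound.

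\paragraph*{Correctness.}
By a union bound, \eqref{eq:acc} holds in every test except with probability $m^{O(1)}2^{-m}\eps^{-3}$. When it does, the true values solve the system.

For a uniform $Z$ we have $\E\beta(Z)\ge2\eps$. Pointwise,
$\beta\le\eps+\sum_{\theta\in\Theta}2\theta\cdot\mathbf 1[\beta\ge\theta]$.
Hence some level $\theta$ satisfies $\Pr_Z[\beta(Z)\ge\theta]\ge\alpha_\theta$. Fix this level, write $\alpha=\alpha_\theta\ge2^{-2\Lambda}$, and call $v$ \emph{good} if $\beta(Z(v))\ge\theta$.

For fixed $s_2,\dots,s_d$, the tuples $Z(v)$ are uniform and pairwise independent as $r$ varies. Averaging over $s_2,\dots,s_d$, the fraction of good points has mean at least $\alpha$ and variance at most $2^{-m}$. It is therefore at least $\alpha/2$, except with probability $4\cdot2^{-m}\alpha^{-2}$. Fix matrices $R_{e,i}$, $e\ge2$, for which this holds.

For large $C_0$, the right-hand side of~\eqref{eq:rare} is at most $\alpha/4$. So for a fixed tuple $(h'_i)_i\in\mathcal H^m$, a random $v$ is good and violates one of the equalities in~\eqref{eq:rare} with probability at least $\alpha/4$. There are $2^{mD}$ tuples. Except with probability $2^{mD}e^{-m(D+1)}\le e^{-m}$, every tuple is thus violated at some good point tested at level $\theta$. When \eqref{eq:acc} holds throughout, all these points are accepted.

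Now suppose that a solution had the wrong value for $P(x)$. Subtracting the true solution would give a tuple $(h_i')_i$ that satisfies the equalities in~\eqref{eq:rare} at every accepted point, and we have just excluded this. The three failure probabilities sum to at most $2^{-\Lambda}$ when $C_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:col}]
If $m>n$, exhaustive evaluation takes time $\Lambda^{O(1)}$. Otherwise, we construct a worst-case sample-aided algorithm at each size $w\le n/m$.

Run the first phase of Lemma~\ref{lem:elim} independently for $j=1,\dots,d$, obtaining lists $\mathcal S_1,\dots,\mathcal S_d$. Put $\mathcal T_j=\mathcal S_1\cup\dots\cup\mathcal S_j$. For an input $x$, define
\[
\mathcal I_j=\bigl\{z:\ z_e\in\mathcal T_j\text{ for }e\le j,\quad z_e\in\mathcal T_j\cup\{x_e\}\text{ for }e>j\bigr\}.
\]
Each $\mathcal I_j$ has $\Lambda^{O(1)}$ elements, and $\mathcal I_0=\{x\}$. The set $\mathcal I_d$ does not depend on $x$, and we take it as the set of examples.

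For $j=d,\dots,1$, evaluate $P$ on $\mathcal I_{j-1}$ by Lemma~\ref{lem:elim} with index $j$. All values that the lemma requires belong to instances in $\mathcal I_j$. The instances in $\mathcal I_{j-1}$ are independent of the phase that generated $\mathcal S_j$. By a union bound, the total error probability is at most $\Lambda^{O(1)}2^{-\Lambda}\le1/3$.

This algorithm has $Q=\Lambda^{O(1)}$ examples and running time $W=T\eps^{-2}\Lambda^{O(1)}$. Let $2^J$ be the largest power of two that is at most $n/m$. Lemma~\ref{lem:boot} computes $P$ at size $2^J$ in time $T\eps^{-2}\Lambda^{O(1)}$. An instance of size $n$ splits into $\Lambda^{O(1)}$ instances of that size, and we solve each of them with error reduction.
\end{proof}

\end{document}
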